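# Uniformly quasiregular maps with Julia sets of positive measure: rigidity without expansion, and a counterexample to the Martin–Mayer conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $n\ge3$, $M$ is a closed connected oriented Riemannian $n$-manifold, and $f\colon M\to M$ is uniformly quasiregular (UQR) of degree $d\ge2$. We write $J$ for its Julia set, $B_f$ for its branch set, $P_f=\bigcup_{k\ge1}f^k(B_f)$, and $\mu$ for its equilibrium measure [OP].

The map $f$ is a *Lattès map* if $f\circ h=h\circ A$, where $h\colon\mathbb R^n\to M$ is quasiregular, the fibres of $h$ are the orbits of a discrete isometry group $\Gamma$, and $A$ is a similarity with $A\Gamma A^{-1}\subset\Gamma$. It is *chaotic* if $\Gamma$ is cocompact and $A$ is expanding.

Martin and Mayer [MM, Conjecture 1.4] conjectured that a UQR map of $S^n$ with $\operatorname{vol}J>0$ is a Lattès map. This is the quasiregular No Invariant Line Fields conjecture. The best previous results known to me are these.

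- The conjecture holds if the conical points have positive measure [MM], and for coarse expanding conformal maps [HP].
- Li, Pankka and Zheng [LPZ, Theorems A and D] proved it, on any $M$, for *expanding* Thurston-type maps and expanding iterated cellular branched covers.
- Kangasniemi [K, Theorem 1.2] proved that $\mu$ is absolutely continuous when $M$ is not a rational homology sphere. He asked whether $f$ must then be a Lattès map; this is stated as a conjecture in [KOPS].
- Fletcher and Martin [FM] excluded wandering domains for maps that expand uniformly near $J$.

Call $P_f$ *tame* if every point of $J$ has a topologically triangulated neighbourhood in which $P_f$ lies in the $(n-2)$-skeleton. No compatibility with $f$ is required.

**Theorem 1.** *Each of the following conditions implies that $f$ is a chaotic Lattès map.*

1. *$\operatorname{vol}J>0$ and $P_f$ is tame.*
2. *$M$ is not a rational homology sphere.*
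3. *$\mu$ is not singular with respect to volume.*
4. *$\limsup_k\frac1k\log|Df^k(x)|>0$ on a set of positive volume.*

For the maps of [LPZ], $P_f$ lies in the $(n-2)$-skeleton of a regular cell complex, so it is tame, and expansion gives $J=M$. Thus (1) contains their rigidity theorem, and it needs neither expansion nor cellularity of the map. Part (2) proves Kangasniemi's conjecture. Part (3) is the analogue of a theorem of Zdunik [Z].

Some hypothesis beyond $\operatorname{vol}J>0$ is necessary.

**Theorem 2.** *For every $n\ge3$ there is a UQR map of $S^n$ whose Julia set has positive volume and which is not a Lattès map. So the Martin–Mayer conjecture is false. The map also has a wandering Fatou component.*

I do not decide whether $J=S^n$, or topological expansion alone, forces a UQR map of $S^n$ to be a Lattès map.

The counterexample uses Mayer's power maps [Ma], conformal traps [IM, MP], and Nash–Kuiper corrugations [Ku], iterated over scales in the spirit of [DT]. It was suggested by Runge's pole pushing and by constructions of wandering domains in transcendental dynamics.

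## 2. Proof of Theorem 1

Normalize $\operatorname{vol}M=1$. We use standard facts on quasiregular maps from [R], and the following from [OP, §§4–6].

- $f$ preserves a bounded measurable conformal structure $G$ (see also [IM]).
- The Picard, Montel and Zalcman theorems hold for quasiregular maps into $M$.
- $\mu$ is an invariant non-atomic probability measure with support $J$, and for continuous $\varphi\in W^{1,n}(M)$,
$$\Big|\int\varphi\,d\mu-d^{-k}\int\varphi\,\det Df^k\Big|\le Cd^{-k/n}\|\nabla\varphi\|_n.\tag{2.1}$$

Estimate (2.1) is in the proof of [OP, Theorem 5.2] for smooth $\varphi$, and extends by approximation.

Fix $\delta>0$ so small that balls of radius $10\delta$ lie in $2$-bi-Lipschitz charts and have $\mu$-measure at most $1/2$. The $K$-quasiregular maps of a ball with image of diameter at most $\delta$ form a normal family. Caccioppoli's inequality gives, for small $r$,
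$$\operatorname{diam}f^k(B(x,2r))\le\delta\ \Longrightarrow\ \int_{B(x,r)}|Df^k|^n\le C.\tag{2.2}$$

A point $x$ is *conical* if, for some $r_j\to0$ and some $k_j$, the maps $v\mapsto f^{k_j}(\exp_x(r_jv))$ converge locally uniformly on a ball to a nonconstant map. Conical points lie in $J$.

The next lemma is essentially [MM, Theorem 1.3]. We include a proof for manifolds.

**Lemma 2.1.** *If the set of conical points is not null, then $f$ is a chaotic Lattès map.*

*Proof.* Call a quasiregular map from a domain of $\mathbb R^n$ to $M$ *flat* if it pulls $G$ back to the Euclidean structure.

Choose a conical density point $x$ of $J$ at which $G$ is approximately continuous, and coordinates in which $G(x)$ is Euclidean. We get rescaled iterates $F_j$ converging to a nonconstant $F$ on a ball $B$, with $F_j^*G$ tending to the Euclidean structure in measure.

Near a non-branch point of $F$, local inverses $u_j$ of $F_j$ converge uniformly to $u=F^{-1}$ on a small ball $W$. Let $|\cdot|_G$ be the Hilbert–Schmidt norm divided by $\sqrt n$. Then $|Du_j|_G^n\le(\kappa_j\circ u_j)\det Du_j$, where $\kappa_j\to1$ boundedly in measure. By lower semicontinuity,
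$$\int_W|Du|_G^n\le\liminf\int_{u_j(W)}\kappa_j\le\int_W\det Du.$$
So equality holds in the arithmetic–geometric mean inequality, and $F$ is flat. The same argument shows that nonconstant limits of flat maps are flat.

Since $x$ is a density point, $F(B)\subset J$. Montel's theorem then gives $J=M$. Zalcman's lemma, applied to $f^k\circ F$, gives a nonconstant flat map $h\colon\mathbb R^n\to M$.

Suppose that $g$ is flat on $\mathbb R^n$ and that $g(a)=h(b)$ at non-branch points $a,b$. By Liouville's theorem, $g=h\circ A$ near $a$ for a Möbius map $A$ with $A(a)=b$. This identity extends to $\mathbb R^n\setminus\{A^{-1}\infty\}$: branch sets do not disconnect, and off them two flat maps with a common value differ locally by a Möbius map.

Taking $g=f\circ h$ gives $f\circ h=h\circ A$. Hence $h$ does not extend continuously to $\infty$, since otherwise $d\deg h=\deg h$. It follows that every Möbius map obtained in this way fixes $\infty$, so it is a similarity.

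Let $\Gamma$ be the group of similarities $\gamma$ with $h\circ\gamma=h$. As $h$ is a discrete map, $\Gamma$ is a discrete group of isometries. It is transitive on fibres without branch points, and by openness and discreteness it is transitive on all fibres. Also $hA\gamma A^{-1}=fhA^{-1}=h$. So $f$ is a Lattès map.

By (2.1) and (2.2), no subsequence of the iterates is normal on any open set. By Montel's theorem, for every ball $U\subset\mathbb R^n$ the set $A^kU$ therefore meets $\Gamma B(0,1)$ for all large $k$. If $A$ were not expanding, this would make $f^k\circ h$ normal on $U$. So $A$ is expanding, and $A^{-k}(\Gamma0)$ becomes dense in $\mathbb R^n$.

By Bieberbach's theorem, $\Gamma0$ lies within bounded distance of an affine subspace on which $\Gamma$ acts cocompactly. That subspace must be $\mathbb R^n$. ∎

**Lemma 2.2.** *If $x$ is not conical and $0<\theta<1$, then $\operatorname{diam}f^k(B(x,\theta^k))\le\delta$ for all large $k$.*

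*Proof.* Let $\tau(r)$ be the first $k$ with $\operatorname{diam}f^k(B(x,r))>\delta$. We may assume that it is always finite.

Suppose $\tau(r_j/2)-\tau(r_j)$ is bounded for some $r_j\to0$. Then $f^{\tau(r_j)-1}$ maps $B(x,r_j)$ to a set of diameter at most $\delta$. By uniform continuity of $f$, it maps $B(x,r_j/2)$ to a set of diameter bounded below. So $x$ is conical, a contradiction.

Hence $\tau(r/2)-\tau(r)\to\infty$, and so $\tau(r)/\log(1/r)\to\infty$. ∎

**Proof of (2), (3) and (4).** Suppose $f$ is not a chaotic Lattès map. Then Lemma 2.2 applies at almost every $x$.

Apply (2.1) and (2.2) to a standard cutoff function for $B(x,\theta^k/4)$ in $B(x,\theta^k/2)$. For large $k$ this gives
$$\mu(B(x,\theta^k/4))\le Cd^{-k/n}.$$
Taking $\theta$ near $1$, we get $\mu(B(x,r))=o(r^n)$ almost everywhere. So $\mu$ is singular. This proves (3), and (2) follows from [K, Theorem 1.2].

Let $E_k=\{x:\operatorname{diam}f^k(B(x,\theta^k))\le\delta\}$. A covering argument and (2.2) give $\int_{E_k}|Df^k|^n\le C\theta^{-nk}$. Thus $\{x\in E_k:|Df^k|>\theta^{-2k}\}$ has volume at most $C\theta^{nk}$. By Borel–Cantelli, $\limsup\frac1k\log|Df^k|\le2\log(1/\theta)$ almost everywhere. Letting $\theta\to1$ proves (4). ∎

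**Proof of (1).** We show that every point of $J$ is conical.

*Step 1: bounded degrees.* Cover $J$ by open stars of points $y_1,\dots,y_q\in J$, subdividing so that these points are vertices. Let $V$ be one such star, with centre $y$ and $(n-2)$-skeleton $\Sigma$. The linear contraction $c_t$ of $V$ to $y$ preserves $V\setminus\Sigma$ for $t<1$.

An iterate $g=f^k$ is a covering over $V\setminus\Sigma$. So $c_t$ lifts, and distinct points of a fibre stay distinct. We deduce:

(∗) Let $W\subset V$ be a domain, and let a component $U$ of $g^{-1}(W)$ have degree $N$. If $t<1$ and $c_t(W)$ lies in a sufficiently small neighbourhood of $w$, then some point of $g^{-1}(w)$ has local index at least $N$.

Indeed, $U\setminus g^{-1}(\Sigma)$ is connected, because $\dim g^{-1}(\Sigma)\le n-2$. Its image under the lifted contraction therefore lies in a single normal neighbourhood.

By [R, Theorem III.4.7] there are $I$ and $\alpha>n$, independent of $k$, such that at every point $z$ of index at least $I$,
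$$\operatorname{dist}(g(z'),g(z))=O(\operatorname{dist}(z',z)^\alpha).\tag{2.3}$$
The images of all such points form a set of zero length.

Suppose $w\in V$ is such an image. Applying (∗) to tiny neighbourhoods $W$ of $w$ shows that every $c_t(w)$, $t<1$, is one too. Hence $w=y$.

Now suppose $z\in J$ and $i(z,f^k)\ge(dI)^{q+1}$. The orbit of $z$ begins with $q+1$ consecutive segments, each of index in $[I,dI)$. Their endpoints lie in $\{y_1,\dots,y_q\}$, so two coincide. By (2.3) this gives an attracting periodic point in $J$, which is impossible.

So local indices are bounded on $J$. Apply (∗) with $W=V$ and decrease $\delta$. We find that all components of $f^{-k}(B(y,\delta))$, for $y\in J$ and $k\ge0$, have uniformly bounded degree.

*Step 2: conical points.* For $x\in J$, let $U_k(s)$ be the component of $f^{-k}(B(f^kx,s))$ containing $x$. For $s<s_1\le\delta$, pull back a logarithmic cutoff function. This gives a continuous $0\le u\le1$ with $u=1$ on $U_k(s)$, $u=0$ off $U_k(s_1)$, and
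$$\int|\nabla u|^n\le C\big(\log(s_1/s)\big)^{1-n}.$$

We use the standard capacitary Poincaré inequality. If $u=1$ on a continuum whose diameter is comparable to that of a ball containing it, or to that of $M$, then the mean of $|u-1|^n$ there is at most $C\int|\nabla u|^n$.

First take $s_1=\delta$. By invariance $\int u\,d\mu\le1/2$, so (2.1) with $k=0$ gives $\int u\le1/2+o(1)$ as $s\to0$. Therefore $\operatorname{diam}U_k(s)\to0$ as $s\to0$, uniformly in $x$ and $k$.

Choose $\eta<\delta/4$ so that $f$ maps sets of diameter at most $4\eta$ to sets of diameter at most $\delta$. Fix $s_1$ so that every $U_k(s_1)$ has diameter at most $\eta$, and fix $s\ll s_1$. Put $r_k=\sup\{\operatorname{dist}(x,z):z\in U_k(s)\}$.

The Poincaré inequality and Morrey's inequality on spheres give $t\in[2r_k,4r_k]$ with $u>0$ on $\partial B(x,t)$. This sphere lies in $U_k(s_1)$, so its first $k$ images have diameter at most $\eta$. By induction and the maximum principle for open maps,
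$$\operatorname{diam}f^j(B(x,t))\le4\eta\qquad(j\le k).$$
Since $x\in J$, this forces $r_k\to0$. Moreover $f^k(\overline B(x,r_k))\supset B(f^kx,s)$. Thus $x$ is conical, and Lemma 2.1 applies. ∎

## 3. Reduction of Theorem 2 to a sequence of maps

Write $x=(x',x_n)$ and $\mathbf e=(0,\dots,0,1)$. The *distortion* of a matrix is $H(A)=|A||A^{-1}|$. Homeomorphisms and embeddings are sense-preserving, and "qc" means quasiconformal.

### 3.1. Tools

We use Sullivan's annulus theorem, with the dilatation bound of Tukia and Väisälä [TV], in two standard forms.

**(A)** If $\psi\colon B(0,2)\to\mathbb R^n$ is a $K$-qc embedding, there is a $K'(n,K)$-qc embedding $\tilde\psi$ with the same image that equals $\psi$ near the boundary and is a similarity on $B(0,1)$.

**(B)** Given qc embeddings of neighbourhoods of finitely many disjoint closed balls of $S^n$, with disjoint images, some qc homeomorphism of $S^n$ agrees with them on the balls.

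From now on, $\Gamma$ is the sense-preserving subgroup of the group generated by the reflections in the hyperplanes $x_i\in\frac13+\mathbb Z$, $i<n$. The Zorich map is
$$Z(x)=e^{x_n}\omega(x').$$
Here $\omega$ maps $[-\frac23,\frac13]^{n-1}$ onto the upper unit hemisphere by a bi-Lipschitz map and is extended by reflection. The fibres of $Z$ are the $\Gamma$-orbits.

For $L$ a power of $4$, Mayer's power map [Ma] is defined by $\Pi(Z(x))=Z(Lx)$ and $\Pi(0)=0$. It is UQR, $|\Pi(z)|=|z|^L$, and $\Pi(tz)=t^L\Pi(z)$ for $t>0$. The branch values of all its iterates lie in $\{z_n=0\}$.

Let $w$ be the winding map that doubles the angle in the first two coordinates.

**Lemma 3.1.** *There are $N\ge1$, $r_0\in(0,\frac1{10})$ and a quasiregular map $Q_0$ of $\mathbb R^n$ such that $Q_0$ preserves $B(0,\frac14)$, equals $w^N$ outside it, equals $\Pi$ near $\overline B(0,r_0)$, and satisfies $Q_0^{-1}(B(0,r_0^L))=B(0,r_0)$.*

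*Proof.* The map $\Pi$ is an iterate of the map induced by doubling about $(-\frac23,\dots,-\frac23,0)$. Double one coordinate at a time.

Doubling $x_n$ induces the qc map $z\mapsto|z|z$. The quotient $\mathbb R^{n-1}/\Gamma$ is two cubes glued along their boundaries. Doubling $x_i$, $i<n$, induces the quotient by the involution that exchanges the cubes and reflects them in the $i$th midplane. This involution is bi-Lipschitz conjugate to a half-turn of $S^{n-1}$.

Hence $\Pi=g_0wg_1\cdots wg_N$ with qc maps $g_i$ fixing $0$. By (B), replace each $g_i$ by a qc map that agrees with it near $0$ and is the identity outside $B(0,\frac14)$. The new composition $Q_0$ has $Q_0^{-1}(0)=\{0\}$, so any small $r_0$ works. ∎

The next proposition is proved in Sections 4 and 5.

**Proposition 3.2.** *For some $L$ and $K$ there are quasiregular maps $p_j\colon\mathbb R^n\to\mathbb R^n$, $j\ge0$, and a compact set $X_0$ of positive volume with the following properties. Write $p_{j,i}=p_{i-1}\circ\dots\circ p_j$.*

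*(a) $p_j=\Pi$ on $\{|z|\ge3\}$.*

*(b) Every $p_{j,i}$ is $K$-quasiregular and has no branch values in $\{|z|>3,\ z_n\ne0\}$.*

*(c) On $X_0$, and on some open ball, $|p_{0,i}|\le3$ for all $i$.*

*(d) Every point of $X_0$ is a limit of points $z$ with $p_{0,i}(z)\to\infty$.*

### 3.2. Proof of Theorem 2

We place the maps $p_j$ in disjoint small balls along the branch set of a single map.

**Scales.** For small $\delta>0$ put
$$c_j=\delta^{j+1}\mathbf e,\quad s_j=\delta^{\alpha j+\beta},\quad m_j=\frac{r_0}{s_j},\qquad\text{where }\alpha=\frac1{L-1},\ \ \beta=\frac{2+\alpha}{L-1}.$$
Then $s_j^L=\delta^{j+2}s_{j+1}$. Take $\delta$ so small that $10\delta<r_0^L$, $m_j>3$ and $m_{j+1}\le m_j^L/2$ for all $j$. Define
$$\zeta_j(z)=\mathbf e+c_j+\delta^{j+1}s_jz,\qquad D_j=\zeta_j(B(0,m_j))=B(\mathbf e+c_j,r_0\delta^{j+1}).$$

**A preliminary correction.** The *islands of index* $i\ge1$ are the balls
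$$D_0,\dots,D_{i-1},\qquad B(\mathbf e,2\delta^{i+2}),\qquad U_*=B(\mathbf e+3\delta\mathbf e,r_0\delta).$$
They cover every $D_l$ with $l\ne i$. Their doubles are pairwise disjoint and lie in
$$\zeta_i\big(\{m_i<|z|<m_{i-1}^L/2,\ z_n\ne0\}\big).$$

Fix $j$. Consider all $i>j$, all islands $I$ of index $i$, and all inverse branches $\psi$ of $\zeta_i\circ p_{j,i}$ on $2I$. These branches exist by (b).

By (a), $i$ is the first index with $|p_{j,i}|\ge m_i$ on $\psi(2I)$. So the sets $\psi(2I)$ are pairwise disjoint. They also lie in a compact subset of $B(0,m_j)$.

Let $\eta_j=\tilde\psi\circ\psi^{-1}$ on each $\psi(2I)$, with $\tilde\psi$ from (A), and let $\eta_j$ be the identity elsewhere. As a limit of finitely many such modifications, $\eta_j$ is qc, uniformly in $j$.

Put $\tilde p_j=\eta_{j+1}p_j\eta_j^{-1}$. This equals $\Pi$ near $\{|z|=m_j\}$. The compositions $\tilde p_{j,i}=\eta_ip_{j,i}\eta_j^{-1}$ are uniformly quasiregular, and
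$$\zeta_i\circ\tilde p_{j,i}\ \text{ is locally a similarity over each island of index } i.\tag{3.1}$$

**The map.** Let $t_j$ be uniformly bi-Lipschitz homeomorphisms, equal to translation by $c_{j+1}$ on $B(0,\frac18)$ and to the identity outside $B(0,\frac14)$. Set
$$q_j(x)=c_{j+1}+s_j^L\,\tilde p_j(x/s_j)\ \ \text{ for }|x|\le r_0,\qquad q_j=t_j\circ Q_0\ \text{ elsewhere}.$$
Define $Q(\delta^j(\mathbf e+x))=\delta^j(\mathbf e+q_j(x))$ for $|x|\le\frac14$ and $j\ge0$, and $Q=w^N$ elsewhere.

The definitions match because $w$ commutes with dilations and with translations along $\mathbf e$. The origin is removable, so $Q$ is quasiregular on $S^n$. It satisfies $Q^{-1}(\mathcal B)=\mathcal B$, where $\mathcal B=\overline B(0,2)$.

Take a Möbius conjugate of $w$ whose branch values miss $\mathcal B$. Precomposing it with a map from (B) gives a quasiregular map $V$ of degree two, equal to the identity on $\mathcal B$, with $V^{-1}(\mathcal B)=\mathcal B\cup\mathcal B'$. Here $\mathcal B'$ is a small ball missing $\mathcal B$ and $\{x_1=x_2=0\}$. Then $(VQ)^{-1}(\mathcal B)$ consists of $\mathcal B$ and $2^N$ further components, near each of which $VQ$ is injective.

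Let $U_0=\mathbf e+\delta\mathcal B$ and $U_1=\delta\mathcal B$. Choose disjoint closed balls $U_2,\dots,U_{2^N}\subset U_*$, and put $\mathcal T=S^n\setminus\mathcal B$. Precomposing $VQ$ with a map from (B), we obtain a quasiregular $f\colon S^n\to S^n$ such that:

- $f(\mathbf e+\delta x)=Q(x)$ for $x\in\mathcal B$;
- $f$ maps each $U_l$, $l\ge1$, onto $\mathcal B$ by a similarity, with $f(x)=x/\delta$ on $U_1$;
- $f$ maps $\overline{\mathcal T}$ into $\mathcal T$ by a Möbius map;
- $f$ maps all remaining points into $\mathcal T$.

So $\mathcal T$ lies in the basin of an attracting fixed point $p$. By construction,
$$f^{j+1}\circ\zeta_j=\zeta_{j+1}\circ\tilde p_j\quad\text{on }B(0,m_j).\tag{3.2}$$

**Uniform quasiregularity.** Let $x\in U_0\setminus\bigcup D_j$, with $x\ne\mathbf e$. Its image is nonzero and misses every ball $\delta^jB(\mathbf e,4\delta)$. After finitely many applications of $x\mapsto x/\delta$, the orbit lies outside all the $U_l$, and it then enters $\mathcal T$. In particular,
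$$\partial D_j\ \text{ lies in the basin of }p.\tag{3.3}$$

Call a maximal run $D_j\to D_{j+1}\to\cdots$ of the returns (3.2) an *episode*. Every initial part of an episode has uniformly bounded distortion.

If an episode ends in some $D_l$, or in some $U_l$ with $l\ge2$, it is conformal by (3.1). If it ends anywhere else, the orbit has no further episode and at most two further nonconformal steps.

Thus, almost everywhere, $Df^k$ is a product of conformal factors, at most one episode or initial part of one, and at most two other values of $Df$. So $f$ is UQR.

**The Julia set.** Each $\eta_j$ fixes the points whose orbits under $p_j,p_{j+1},\dots$ are bounded. So by (c), a point $x\in\zeta_0(X_0)$ visits $D_0,D_1,D_2,\dots$ in turn, and it is not attracted to $p$.

By (d), some image of any connected neighbourhood of $x$ meets some $\partial D_j$. By (3.3), $x$ is on the boundary of the basin of $p$. Hence $\zeta_0(X_0)\subset J$, and $\operatorname{vol}J>0$.

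**A wandering component.** On the $\zeta_0$-image of the ball in (c), the iterates omit $\mathcal T$, so they are normal. By (3.3), the Fatou component containing its $j$th return lies inside $D_j$. These components are all distinct.

**$f$ is not a Lattès map.** Suppose $f\circ h=h\circ A$. The set omitted by $h$ is finite and backward invariant, so each of its points has only one preimage. As $f$ is locally injective at its fixed point $p$ and has degree at least two, $p=h(x_0)$ for some $x_0$.

After composing $A$ with a deck transformation, $A(x_0)=x_0$. Since $p$ is attracting, $A$ is a contraction. So all of $h(\mathbb R^n)$ is attracted to $p$, contradicting $\operatorname{vol}J>0$. ∎

## 4. Inserting maps at many scales

Composing deformations at nested scales usually multiplies their distortions. When the deformations are centred on a hyperplane, corrugations prevent this.

**Lemma 4.1.** *There is an increasing function $\Phi$, depending only on $n$, such that for all $K,C$ there is $C'$ with the following property. Let $\Lambda'\subset\{x_n=0\}$ and*
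$$\Sigma=\{|x_n|<\tfrac1{20},\ \operatorname{dist}(x',\Lambda')>\tfrac1{10}\}.$$
*Let $F\colon\Sigma\to\mathbb R^n$ be a smooth local diffeomorphism with $H(DF)\le K$ and $|D^2F|\le C|DF|$. Then there is a diffeomorphism $\phi$ supported in $\Sigma$ such that:*

- *$H(D\phi)\le C'$ and $|D^2(F\phi)|\le C'|D(F\phi)|$ on $\Sigma$;*
- *$H(D(F\phi)(x))\le\Phi(H(DF(x)))$ if $x\in\Sigma$ and $|x_n|\le1/C'$;*
- *$H(D(F\phi)(x))\le7$ if moreover $\operatorname{dist}(x',\Lambda')\ge\frac3{10}$.*

*If a subgroup of $\Gamma$ preserves $\Lambda'$ and commutes with $F$, then it commutes with $\phi$.*

*Proof.* Let $\psi_a=\mathrm{id}+\Xi_a$ be a smooth family of diffeomorphisms of $\mathbb R^n$, with $a$ in a compact convex set. Assume that they are supported in a fixed horizontal slab, and that $(D\psi_a)^{-1}$ and the $C^2$ norm of $\Xi$ in all variables are bounded.

Given a Lipschitz function $a(x')$, let $a_N$ be its radial mollification at scale $1/N$, and put
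$$\phi(x)=x+N^{-1}\Xi_{a_N(x')}(Nx).$$
Then $D\phi(x)=D\psi_{a(x')}(Nx)+O(1/N)$ and $D^2\phi=O(N)$. For large $N$, $\phi$ is a proper local diffeomorphism, hence a diffeomorphism.

We precompose $F$ with $n$ such maps. Each $N$ is chosen large in terms of $K$, $C$ and the earlier choices.

Let $m(x')=|DF(x',0)|$ for the original $F$. Let $\beta\in[0,1]$ be a fixed Lipschitz function of $\operatorname{dist}(x',\Lambda')$, equal to $0$ below $\frac15$ and to $1$ above $\frac14$. All our families will be the identity where $\beta=0$.

*Steps $i=1,\dots,n-1$.* Let $F$ denote the current map and $g$ the metric it induces on the plane $\{x_n=0\}$. Let $\xi$ be the horizontal vector with $\xi_i=1$ that is $g$-orthogonal to $\ker dx_i$, and put $l=|\xi|_g$. Let $\nu$ be the vector with $\nu_n>0$ for which $DF\nu$ has length $l$ and is normal to the image of the plane.

For $b\ge0$, parametrize the graph of $b\cos2\pi X$ with constant speed $v(b)$, by an odd function $X_b(t)$ with $X_b(t+1)=X_b(t)+1$. Then $\max(1,4b)\le v(b)\le1+4b$.

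Write $y=t\xi+z\nu+y''$ with $y''_i=y''_n=0$. Let $\psi_{\xi,\nu,b}$ fix $y''$ and act by
$$(t,z)\mapsto\big(T,\ z+b\,\vartheta(z)\cos2\pi T\big),\qquad T=t+\vartheta(z)(X_b(t)-t).$$
Here $\vartheta\in[0,1]$ is a cutoff, equal to $1$ near $0$, with $|b\vartheta'|<\frac12$ for all relevant $b$. This map is a composition of two diffeomorphisms, each changing one coordinate.

Take $b=\beta m/l$. Up to an arbitrarily small relative error, the step changes $g$ to
$$g+(v(b)^2-1)\,l^2\,dx_i^2.$$
The earlier steps did not change the length of the $i$th coordinate vector, apart from small errors, so $l^2\le2m^2$. The added coefficient therefore lies in $[0,30m^2]$, and it is at least $14m^2$ where $\beta=1$.

*Step $n$.* Normalize $\nu$ by $|DF\nu|=m$ instead, and use
$$\psi(y)=y+\vartheta_1(y_n)\,\beta\,(\nu-\mathbf e).$$
Here $\vartheta_1$ has compact support, $\vartheta_1(0)=0$, $\vartheta_1'(0)=1$, and $-\varepsilon\le\vartheta_1'\le1$. For small $\varepsilon$ this is a diffeomorphism.

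Where $\beta=1$, the final derivative along the plane has singular values between $m$ and $\sqrt{31}\,m$, up to small errors. So its distortion is less than $6$.

At any point of the plane, the matrices $D\psi_a$ used above do not depend on the widths of $\vartheta$ and $\vartheta_1$. They and their inverses are bounded in terms of the original distortion at that point. This gives $\Phi$. The $C^2$ bounds extend both estimates to a slab of uniform thickness.

Finally, take each $N$ divisible by $3$. An element of $\Gamma$ then changes the phase $t$ to $\pm t$ plus an integer. Since $X_b$ is odd and cosine is even, the construction is equivariant. ∎

Put $\Lambda_g=L^{-g}\Gamma0$. These sets increase with $g$, and $\Lambda_g$ is $\frac23L^{-g}$-separated. The *generation* of $\lambda$ is the least $g\ge0$ with $\lambda\in\Lambda_g$. Let
$$W=\{0<|x|\le1,\ |x_n|\le|x'|/2\}.$$
Call a qc homeomorphism $\sigma$ supported in the closed unit ball *$K_0$-regular* if it is smooth near $W$ and satisfies, on $W$,
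$$H(D\sigma)\le K_0,\qquad|D\sigma|\le K_0/|x|,\qquad|D^2\sigma|\le K_0|D\sigma|/|x|.$$
No uniform bound is imposed off $W$.

**Lemma 4.2.** *For each $K_0$ there are $c\in(0,\frac1{30}]$ and $C_*$ such that the following holds for all large $L$ and all $k$.*

*For each $\lambda$ of generation $g\le k$, let $\sigma_\lambda$ be a $K_0$-regular map rescaled to $B_\lambda=\overline B(\lambda,cL^{-g})$. Assume that the family is $\Gamma$-equivariant, and let $\tau_g$ be the product of the maps of generation $g$. Then there are an equivariant qc homeomorphism $\Psi$, equal to the identity for $|x_n|\ge1$, and a function $g(x)\in\{0,\dots,k\}$, such that*
$$H\big(D\Psi(x)\,D\tau_{g(x)}(x)^{-1}\big)\le C_*\quad\text{a.e.}$$
*If $x\in B_\lambda$ and $|x'-\lambda|\le|x_n|$, then $g(x)$ is the generation of $\lambda$. If that generation is $0$, then $\Psi(x)=\sigma_\lambda(x)$.*

*Proof.* Put $K_1=7K_0$, $K=\max(K_1,\Phi(K_1))$ and $C=20K_1$. Take $C'$ from Lemma 4.1, and let $c=\min(1/C',1/30)$. Let $\Sigma_0=\mathbb R^n$ and, for $g\ge1$,
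$$\Sigma_g=\{|x_n|<L^{-g}/20,\ \operatorname{dist}(x',\Lambda_{g-1})>L^{-g}/10\}.$$
The map $\tau_g$ is supported in $\Sigma_g$.

Define $F_0=\tau_0$ and $F_g=F_{g-1}\phi_g\tau_g$, where $\phi_g$ comes from Lemma 4.1, applied to $F_{g-1}$ on $\Sigma_g$ after rescaling by $L^g$. To justify this we prove by induction:

$(I_g)$ On $\Sigma_g$ the map $F_{g-1}$ is smooth, $H(DF_{g-1})\le K$, and $|D^2F_{g-1}|\le CL^g|DF_{g-1}|$. Where also $\operatorname{dist}(x',\Lambda_{g-1})\le\frac3{10}L^{-g}$, we have $H(DF_{g-1})\le K_1$.

Suppose $F_g$ is constructed, and let $\lambda$ have generation $g_0\le g$. Put $E=F_{g_0-1}\phi_{g_0}$, or $E=\mathrm{id}$ if $g_0=0$. On $B_\lambda$ we have $H(DE)\le7$ and $|D^2E|\le|DE|/(cL^{-g_0})$.

On $\overline B(\lambda,cL^{-g})$ we have $F_g=E\sigma_\lambda$, since the later supports miss this ball. On the part of this ball where $|x_n|\le|x'-\lambda|/2$, the chain rule gives
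$$H(DF_g)\le K_1,\qquad|D^2F_g|\le2K_1|DF_g|/|x-\lambda|.\tag{4.1}$$

Now let $x\in\Sigma_{g+1}$. Then $|x_n|\le|x'-\lambda|/2$ for every $\lambda\in\Lambda_g$. If $x$ lies in one of the balls $\overline B(\lambda,cL^{-g})$, then (4.1) gives $(I_{g+1})$ at $x$. For $L\ge1/c$ this covers the last assertion of $(I_{g+1})$.

Otherwise $\tau_g$ is the identity near $x$, which settles the case $g=0$. For $g\ge1$ there are two possibilities.

- If $x\in\Sigma_g$, then Lemma 4.1 and $(I_g)$ give $H(DF_g)\le K$ and $|D^2F_g|\le C'L^g|DF_g|$.
- If $x\notin\Sigma_g$, then $F_g=F_{g-1}$ near $x$. Estimate (4.1) for $g-1$ gives $H(DF_g)\le K_1$ and $|D^2F_g|\le(2K_1/c)L^g|DF_g|$.

For large $L$, both imply $(I_{g+1})$.

Let $\Psi=F_k$, and let $g(x)$ be the largest $g\le k$ with $x\in\Sigma_g$. Near $x$ we have $\Psi=F_{g(x)}$. Since $\phi_g$ and $\tau_g$ preserve $\Sigma_g$, the estimate holds with $C_*=KC'$.

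Finally, the cone $\{|x'-\lambda|\le|x_n|\}$ misses $\Sigma_g$ whenever $\lambda\in\Lambda_{g-1}$. This gives the last two assertions. ∎

## 5. Proof of Proposition 3.2

We modify $\Pi$ so that it has an invariant spindle, and identify the spindle with the exterior of a long thin tube. Lemma 4.2 does this on all preimages of the spindle at once. The tube is then made to accumulate on a set of positive volume. The constants are chosen in the order $K_0$, $c$, $R$, $L$.

### Step 1. Regular maps from tubes

Let $\mathcal A$ be the closed negative vertical half-axis, including $\infty$. Define a diffeomorphism
$$\operatorname{Cyl}\colon S^n\setminus\mathcal A\to\mathbb R\times\mathbb R^{n-1},\qquad\operatorname{Cyl}(x)=(-\log|x|,\,u(x)).$$
Here $u(x)$ is the stereographic projection of $x/|x|$ from $-\mathbf e$, suitably oriented. The set $\mathcal C=\mathcal A\cup\{|u|\ge R\}$ is a closed cone about $\mathcal A$, thin when $R$ is large.

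Fix a diffeomorphism $\chi$ of $S^n$ that is the identity on a small ball $B(0,2a)$ and maps $\mathcal A$ onto the segment $I=[0,y]$, where $y=-\mathbf e/2$. It can be obtained by modifying a Möbius map near $0$.

By the smooth disc theorem, fix a diffeomorphism $\Omega$ of $S^n$ with $\Omega\circ\operatorname{Cyl}\circ\chi^{-1}=\mathrm{id}$ on $D=S^n\setminus B(0,1)$. Fix $R_0$ so that $\operatorname{Cyl}\circ\chi^{-1}$ maps $D\cup(W\cap\{|x|\ge a\})$ into the box $\{|s|,|u|<R_0\}$.

Let $R\ge R_0+2$. A *tube* is a smooth embedding $T\colon\mathbb R\times\overline B^{n-1}(0,R+1)\to\mathbb R^n$, together with similarities $N_s$, such that:

- the ratio of $N_s$ is nondecreasing for $s\ge0$;
- each $T_s=N_s\circ T(s+\cdot,\cdot)$ is $\varepsilon_0$-close to the identity in $C^2$ on $\{|s|,|u|\le R+1\}$.

Here $\varepsilon_0$ is a small constant depending only on $n$ and $R_0$. The tube is *finite* if $T\circ\operatorname{Cyl}$, restricted to $\{|u|\le R\}$, extends to a qc homeomorphism $\Theta$ of $S^n$. We require no bound on the dilatation of $\Theta$.

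For a finite tube and $s\ge0$, put $\Theta_s(x)=N_s\Theta(e^{-s}x)$. Off $\mathcal C$ this equals $T_s\circ\operatorname{Cyl}$.

Use a fixed cutoff inside the box of size $R_0+1$ to make $T_s$ the identity on the box of size $R_0$. The modified map is $C^1$-close to the identity on the larger box, so it is still an embedding with the same image. Call the resulting homeomorphism $\Theta_s'$, and put
$$\sigma^s=\Omega\circ\Theta_s'\circ\chi^{-1}.$$

This map is the identity on $D$. **It is $K_0$-regular, with $K_0$ independent of $R$, $T$ and $s$.** On any fixed compact part of $W$ this follows from the $C^2$ bounds. For large $t$, near $W\cap\{|x|=e^{-t}\}$ we have
$$\sigma^s(x)=\Omega\circ(N_sN_{s+t}^{-1})\circ T_{s+t}\circ\operatorname{Cyl}(e^tx).$$
The similarity $N_sN_{s+t}^{-1}$ has ratio at most $1$. On $\mathbb R^n\cap\Omega^{-1}(\overline B(0,1))$ the quantities $H(D\Omega)$, $|D\Omega|$ and $|D^2\Omega|/|D\Omega|$ are bounded, as one sees near $\infty$ by inversion. The chain rule proves the claim.

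Now take $c$ from Lemma 4.2. Conjugate $\chi$ and $\sigma^s$ by $x\mapsto cx$, rescale $a,y,I$ accordingly, and replace $\Omega$ by $c\Omega$ and $\Theta$ by $\Theta(\cdot/c)$.

Define the *spindle* $S=\chi(\mathcal C)$. Then
$$\sigma^s(\chi(x))=\Omega N_s\Theta(e^{-s}x)\qquad(x\in\mathcal C).\tag{5.1}$$
Off $S$, the distortion of $\sigma^s$ is bounded independently of $T$ and $s$, because $\operatorname{Cyl}$ has bounded distortion on $\{|u|\le R\}$.

### Step 2. A UQR map preserving the spindle

We use $Z$ to regard equivariant homeomorphisms of $x$-space, equal to the identity for $|x_n|\ge1$, as homeomorphisms of $z$-space. This changes distortions by a bounded factor. Since $Z$ is injective on $B(0,\frac13)$, we also regard $S$ and $I$ as subsets of $z$-space.

Choose a smooth vector field equal to $\chi_*(x\partial_x)$ near $I$, and to $x\partial_x$ outside a compact subset of
$$\{x_n<-a,\ |x'|<|x_n|,\ |x|<c\}.$$
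Let $V_t$ be its flow. The point $y$ is a sink whose basin contains $I\setminus\{0\}$.

Put $\ell=\log L$. The diffeomorphism $h_2=L^{-1}V_\ell$ is supported in $\{x_n<-a/L,\ |x'|<|x_n|,\ |x|<c\}$. Extend it equivariantly.

In $z$-space, $I$ is a radial segment and $\mathcal H=\{x_n\le-a\}$ is the ball $\{|z|\le e^{-a}\}$. Let $\pi$ be the nearest-point projection to $I$. Flow for a long time along $\pi(z)-z$, cut off very near $I$ and outside a neighbourhood of $\mathcal H$. This gives a bi-Lipschitz map $h_1$, independent of $L$, such that:

- $h_1$ is supported in $\{|z|<e^{-a/2}\}$ and is the identity near $I$;
- $h_1(\mathcal H)$ lies in the part of the basin of $y$ where $|x|<c$.

Fix $R$ so large that $S\subset\{|x'|\le|x_n|,\ |x|<c\}$, and that near $S$ we have $h_1=\mathrm{id}$ and the vector field is $\chi_*(x\partial_x)$. Then take $L$ large, and put
$$P=\Pi\circ h_2\circ h_1.$$
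On $S$, and on a forward invariant neighbourhood of $y$ independent of $L$,
$$P(\chi(x))=\chi(Lx).\tag{5.2}$$
For large $L$, the set $P(\mathcal H)=V_\ell(h_1\mathcal H)$ lies in that neighbourhood.

An orbit of $P$ follows $\Pi$ as long as $x_n\ge-a/L$. Once this fails, it enters $\mathcal H$ in one step, and after one more step it follows (5.2) forever. So $P$ is UQR. Also $P=\Pi$ on the completely invariant set $\{|z|>1\}$.

A point of generation $g$ can be written uniquely as $\lambda=L^{-g}\gamma(0)$ with $\gamma\in\Gamma$. Put $A_\lambda=L^{-g}\gamma$ and $S_\lambda=A_\lambda S\subset B_\lambda$.

We have $h_2h_1(S)=L^{-1}S$. For $g\ge1$ and $L>2c/a$, the ball $B_\lambda$ misses the supports of $h_1$ and $h_2$. Therefore
$$P^{-k}(S)=\bigcup_{\lambda\in\Lambda_k}S_\lambda,\qquad P^g=A_\lambda^{-1}\ \text{ on }S_\lambda.\tag{5.3}$$

### Step 3. A tube accumulating on a set of positive volume

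Let $X\subset\mathbb R^n$ be an Osgood arc of positive volume. Since $n\ge3$, removing $X$ does not disconnect any of its connected neighbourhoods. So there is a bounded proper ray in $S^n\setminus X$ that accumulates at every point of $X$. By general position we may take it to be a smooth unit-speed embedding $\gamma\colon[-1,\infty)\to\mathbb R^n\setminus X$.

Choose an oriented orthonormal normal frame $e_i(t)$. The map $E(t,v)=\gamma(t)+\sum v_ie_i(t)$ embeds a region $\{|v|<\varepsilon(t)\}$ into a bounded subset of $\mathbb R^n\setminus X$. Put
$$T(s,u)=E(t(s),\rho(s)u),\qquad t'=\rho,\quad t(-\infty)=0.$$
Let $N_s$ send $T(s,0)$ to $0$, and $\rho(s)$ times the frame $(\gamma',e_1,\dots,e_{n-1})$ to the standard basis.

Take $\kappa>0$ small. Require that $(\log\rho)'=\kappa$ for $s\le-1$, that $\rho$ is nonincreasing for $s\ge0$, and that the first two derivatives of $\log\rho$ are $O(\kappa)$. Then $T$ is a tube, provided $\rho$ is small enough in terms of $\varepsilon$ and the derivatives of $E$ within distance $1$ of $t(s)$.

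This can be achieved with $t(s)\to\infty$. Alternate between letting $\rho$ decay at rate $\kappa$ for as long as needed, which advances $t$ by only $O(\rho/\kappa)$, and holding $\rho$ constant while $t$ advances by $1$.

For each $k$, define $T^k$ to agree with $T$ for $s\le k\ell+R+1$, and then switch permanently to $(\log\rho)'=-\kappa$.

The tube $T^k$ is finite. Indeed, in the coordinates $(t,v)$, the map $T^k\circ\operatorname{Cyl}$ near $0$ and near $\infty$ is a constant plus a homogeneous map of degree $\kappa$ and $-\kappa$, respectively. Each of these takes a round cone onto a round cone, so it extends homogeneously to a qc map of a full neighbourhood. Thus $T^k\circ\operatorname{Cyl}$ extends to a qc embedding near the closed quasiball $S^n\setminus\operatorname{int}\mathcal C$, and (B) gives $\Theta$.

### Step 4. Assembly

Fix $k$ and use the tube $T^k$. For $0\le j\le k$, let $\Psi_j$ be given by Lemma 4.2 for the generations $g\le k-j$, with
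$$\sigma_\lambda=A_\lambda\,\sigma^{(j+g)\ell}A_\lambda^{-1}.$$

**Claim.** *The maps $Y_j=\sigma^{k\ell}\circ P^{k-j}\circ\Psi_j^{-1}$ have distortion bounded independently of $j$ and $k$.*

Each $Y_j$ is quasiregular, so it suffices to estimate it at $\Psi_j(x)$ for almost every $x$.

Suppose $x$ lies in no $S_\lambda$ of generation at most $k-j$. Then $P^{k-j}(x)\notin S$ by (5.3). By Steps 1 and 2 and Lemma 4.2, all three factors have bounded distortion.

Suppose $x\in S_\lambda$, of generation $g\le k-j$. By (5.1), (5.2) and (5.3), on $S_\lambda$ we have
$$\sigma^{k\ell}\circ P^{k-j}=\big(\Omega N_{k\ell}N_{(j+g)\ell}^{-1}\Omega^{-1}A_\lambda^{-1}\big)\circ\sigma_\lambda.$$
The map in parentheses has uniformly bounded distortion. By Lemma 4.2, so does $\Psi_j\circ\sigma_\lambda^{-1}$ on $\sigma_\lambda(S_\lambda)$. This proves the claim.

For $j<k$ put $p_j^k=\Psi_{j+1}\circ P\circ\Psi_j^{-1}$. Since $Y_i\circ p^k_{j,i}=Y_j$, all compositions $p^k_{j,i}$ are $K$-quasiregular with a single $K$. Each $\Psi_j$ is the identity on $\{|z|\ge3\}$. So (a) and (b) hold for these finite sequences.

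Let $\xi$ lie in $X$, or in a fixed ball far from the tube. Then $\Theta^{-1}(\xi)\in\mathcal C$. Since $\Psi_j=\sigma^{j\ell}$ on $S$, equations (5.1) and (5.2) give
$$p^k_{0,i}\big(Z(\Omega N_0\xi)\big)=Z(\Omega N_{i\ell}\xi)\in Z(B(0,c))\subset B(0,3).$$
This is (c) for $X_0=Z(\Omega N_0X)$, a set of positive volume that does not depend on $k$.

Finally, let $x_t=ce^{-t}\mathbf e$, with $t$ large and $k\ell\ge t$. Then $\Psi_0(x_t)=\sigma^0(x_t)=\Omega N_0T(t,0)$. So the point $z_t=Z(\Omega N_0T(t,0))$ does not depend on $k$, and
$$p^k_{0,i}(z_t)=Z(L^ix_t)\qquad\text{whenever }i\le k\text{ and }L^i|x_t|\ge1.$$
The right side tends to $\infty$ with $i$, and the points $z_t$ accumulate at every point of $X_0$.

By (a) and the maximum principle, the maps $p_j^k$ are locally uniformly bounded. Take a diagonal limit $p_j$ as $k\to\infty$. It satisfies (a), (c), (d) and the dilatation bound in (b).

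Over a ball in $\{|z|>3,\ z_n\ne0\}$, each $p^k_{j,i}$ has a full set of inverse branches with disjoint images. By Hurwitz's theorem, their subsequential limits form a full set of inverse branches of $p_{j,i}$. This gives the rest of (b), and completes the proofs of Proposition 3.2 and Theorem 2. ∎
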